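\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Rg}{\mathcal{R}}
\newcommand{\tchi}{\widetilde\chi}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\fl}{\operatorname{flat}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\allowdisplaybreaks

\title[The singular set of the fractional mean curvature flow]{The singular set of a generic fractional \\ mean curvature flow has codimension at least $2s$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, in every dimension $n\ge2$ and for every $s\in(0,1)$, almost every level set of the fractional mean curvature flow is smooth outside a closed set of parabolic Hausdorff dimension at most $n-s$. This is the exponent dictated by the scaling of the energy, and it cannot be lowered below $n-1$. The same bound holds for all strictly mean convex and all strictly star-shaped initial sets.

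No monotonicity formula is used. The proof relies on a Harnack Inequality for the distance between two disjoint viscosity subsolutions, which requires no regularity, minimality or area bound, and on an integral estimate for the nonlocal mean curvature of the level sets.
\end{abstract}

\maketitle

\section{Introduction}

When two solutions of a geometric equation are ordered, their distance behaves like a positive supersolution of the linearized equation. Making this precise across singularities is the key to the strict maximum principles for minimal hypersurfaces of Simon~\cite{Sim} and Ilmanen~\cite{Ilm}; see also~\cite{CM1}. For minimizers of the fractional perimeter, it was achieved by Dipierro, Savin and Valdinoci~\cite{DSV}, by means of the Harnack Inequality of Cabr\'e and Cozzi~\cite{CC}. The proof in~\cite{DSV} needs tangent cones, area bounds, and the knowledge that the singular set is small.

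In this article we reverse the order of these ideas. We estimate the distance between two solutions without knowing anything about their singularities, and we deduce that the singular set is small. This allows us to treat the fractional mean curvature flow, for which the tools just listed are not available.\medskip

The setting is the following. Let $n\ge2$, $s\in(0,1)$ and
$$\sigma:=1+s,\qquad K(z):=|z|^{-n-s},\qquad \tchi_G:=1-2\chi_G.$$
The fractional perimeter and the nonlocal mean curvature of a set $G\subseteq\R^n$ are (see~\cite{CRS})
$$P(G):=\iint_{G\times G^c}K(x-y)\,dx\,dy,\qquad H_G(x):=\mathrm{p.v.}\int_{\R^n}\tchi_G(y)K(x-y)\,dy.$$
The fractional mean curvature flow moves $\partial G$ with outer normal velocity $-H_G$. It arises as the limit of nonlocal threshold dynamics~\cite{CS}. It is smooth for a short time~\cite{JL}, but it may form singularities even in the plane~\cite{CSiV}. It is continued past them by the viscosity solution of
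\begin{equation}\label{LS}
\partial_tu+|\nabla u|\,H_{\{u(\cdot,t)\ge u(x,t)\}}(x)=0,\qquad u(\cdot,0)=u_0,
\end{equation}
see~\cite{Imb,CMP}. Exceptional level sets of $u$ may acquire an interior~\cite{CDNV}.

We call a point of $\{u=\lambda,\ t>0\}$ \emph{regular} if, in a neighborhood of it and up to a rotation,
$$\{u\ge\lambda\}=\{x_n\le v(x',t)\}\qquad\text{and}\qquad\{u\le\lambda\}=\{x_n\ge v(x',t)\},$$
where $v$ and all its derivatives in $x'$ are Lipschitz in $(x',t)$, and the law of motion holds pointwise for almost every $t$. The other points form the \emph{singular set} $S^\lambda$, which is closed in $\{t>0\}$.

We use the parabolic distance $\max\{|x-y|,|t-t'|^{1/\sigma}\}$, whose balls are the cylinders $Q_r(x,t):=B_r(x)\times(t-r^\sigma,t+r^\sigma)$. For this distance, a smoothly moving hypersurface has Hausdorff dimension $n+s$. Our main result is the following:

\begin{theorem}\label{MAIN}
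Let $u_0\in C^\infty(\R^n)$ be constant outside a compact set, and let $u$ be the viscosity solution of~\eqref{LS}.

Then, for almost every $\lambda$, the parabolic Hausdorff dimension of $S^\lambda$ is at most $n-s$.
\end{theorem}

By slicing, for these levels and almost every time the singular set has dimension at most $n-1-2s$. If $n=2$ and $s>1/2$, the evolving curves are smooth outside a closed set of times of dimension at most $\frac{2-s}{1+s}<1$.

In two natural cases there is no exceptional level:

\begin{corollary}\label{COR}
Let $G\subset\R^n$ be a bounded smooth open set with outer normal $\nu$. Assume that either $H_G>0$ on $\partial G$, or $x\cdot\nu>0$ on $\partial G$.

Then, the singular set of the level set flow of $\partial G$ has parabolic Hausdorff dimension at most $n-s$.
\end{corollary}

The exponent $n-s$ is the scaling exponent of the energy $P$, in the same way as $1$ is for the Navier--Stokes equations in~\cite{CKN}. It cannot be replaced by a number smaller than $n-1$, because thin annuli collapse onto spheres (see Section~\ref{END}). Hence Theorem~\ref{MAIN} is asymptotically sharp as $s\nearrow1$. We do not know the optimal exponent for a fixed $s$.

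The estimate on the distance is the following. Subsolutions, defined in Section~\ref{VISC}, are closed sets whose outer normal velocity is at most $-H$ in the viscosity sense. Two ordered solutions give two subsolutions, namely the smaller set and the complement of the larger one. We write $E_t$ for the time slices of $E$, and $\omega(y):=(1+|y|^2)^{-(n+s)/2}$.

\begin{theorem}\label{HAR}
Let $I\supset[-1,0]$ be an open interval and let $E$, $F\subseteq\R^n\times I$ be disjoint closed sets which are subsolutions in $B_2\times I$.

Then, for some $c>0$ depending only on $n$ and $s$,
$$\dist(E_0\cap B_1,F_0)\ge c\inf_{t\in[-1,0]}\int_{\R^n\setminus(E_t\cup F_t)}\omega(y)\,dy.$$
\end{theorem}

This is a quantitative counterpart of the strict maximum principle in~\cite{DSV}. It assumes that the two sets do not touch, but it makes no assumption on their structure, and it applies in particular to static viscosity solutions.\medskip

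For the classical mean curvature flow, almost everywhere regularity of almost every level set goes back to Evans and Spruck~\cite{ES}, via Brakke's theorem~\cite{Bra}. White~\cite{Whi} found the sharp dimension of the singular set in the mean convex case; see~\cite{BK,CM2} for surfaces in $\R^3$. In the nonlocal setting, regularity has been studied for minimizers~\cite{CRS,SV}, stable sets~\cite{CSeV}, stationary sets~\cite{WW} and generic exterior data~\cite{DFV}. For weak solutions of the flow, the closest result that we know in the literature is Cameron's eventual Lipschitz regularization of sets that are close to a graph~\cite{Cam}.\medskip

Section~\ref{PLAN} describes the strategy, and Section~\ref{VISC} collects the facts on viscosity flows that we need. Theorem~\ref{HAR} is proved in Section~\ref{GEO}. Section~\ref{INT} contains an integral bound for the curvature, and Section~\ref{BLOW} the blow-up analysis. The proof of Theorem~\ref{MAIN} is completed in Section~\ref{END}. The smoothness of flat flows is proved in Appendix~\ref{APP}.

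\section{The plan of the proof}\label{PLAN}

After a relabeling of the levels, $u$ satisfies two global bounds. It is Lipschitz in time, and at each time the curvature of its level sets is, in a weak sense, a finite measure on $\R^n$.

Consider a cylinder of radius $r$ and a level $\lambda$. If the cylinder carries a small amount of this measure, then $\{u>\lambda\}$ almost minimizes $P$ there at most times. If the layer $\{|u-\lambda|<r^{\sigma-\e}\}$ is thin, then its two sides barely move for a long time. In either case we show that the singular points can be covered by $C\theta^{1-n}$ cylinders of radius $\theta r$. Up to small losses in the exponents, the first condition fails on at most $r^{-n-1}$ cylinders, and in each of them the second one fails for a set of levels of measure $r^\sigma$. The product of these two numbers is $r^{-(n-s)}$. Counting over an ordered family is a common device in generic regularity, see~\cite{FRS,CMS}.

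The thin layer is the delicate case, since the blow-up limit need not be a minimizer and at first nothing is known about it. As in~\cite{DSV}, the normalized width of the layer converges on the regular part to a positive supersolution $\rho$ of the Jacobi equation, because the contribution of the singular part has a sign. We use the distance estimates twice: to bound the area of the limit, and to prove that $\rho$ tends to infinity at every singular point. Truncations of $\rho$ then serve as cut-off functions, and yield the stability inequality across the singular set. This inequality bounds the size of that set.

\section{Viscosity flows and a regularity criterion}\label{VISC}

The constants $C$ and $c$ are positive and may change from line to line. If a closed set $G$ has an exterior tangent ball at $x$, then $H_G(x)\in(-\infty,+\infty]$ is well defined. By Fatou's Lemma,
\begin{equation}\label{LSC}
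H_G(x)\le\liminf H_{G_j}(x_j)
\end{equation}
if $x_j\to x$, the exterior balls at $x_j$ converge to one at $x$, and $G$ contains all limits of points of $G_j$.

A closed set $E\subseteq\R^n\times I$ is a \emph{subsolution} in $\Omega\times I$ if, at every $(x,t)\in E$ with $x\in\Omega$:
\begin{itemize}
\item[(a)] $\dist(x,E_{t'})\to0$ as $t'\nearrow t$;
\item[(b)] if $\varphi$ is $C^2$ in space and $C^1$ in time, $\nabla\varphi(x,t)\ne0$, and the restriction of $\varphi$ to $E\cap\{t'\le t\}$ has a local maximum at $(x,t)$, then $|\nabla\varphi|\,H_{E_t}(x)\le\partial_t\varphi$ at $(x,t)$.
\end{itemize}
A \emph{flow} in $\Omega\times I$ is a pair $(E,F)$ of subsolutions with $E\cup F=\R^n\times I$ and $|E\cap F|=0$. Regular and singular points of $E\cap F$ are defined as in the Introduction.

We recall from~\cite{Imb,CMP} that~\eqref{LS} has a unique viscosity solution when $u_0$ is continuous and constant outside a compact set, that the comparison principle holds, and that solutions are preserved by continuous monotone relabelings. The sets $\{u\ge\lambda\}$ and $\{u\le\lambda\}$ are subsolutions in $\R^n\times(0,+\infty)$. Indeed, (a) follows by comparison with shrinking balls, and (b) is the viscosity inequality; maxima relative to the past are handled by subtracting $\e/(t-t')$ and using~\eqref{LSC}. These two sets form a flow for all but countably many $\lambda$.

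We often use (b) by \emph{sliding}, in the following sense. Let $h(t)$ be the maximum of a smooth function $\varphi(\cdot,t)$ on $E_t\cap D$, with $D\subset\Omega$ compact. Suppose that the maximum points stay away from $\partial D$ and from $\{\nabla\varphi=0\}$. Then $H_{E_t}\ge-C$ at these points. Also, $h$ is upper semicontinuous, and left continuous by~(a). Applying (b) at the first time at which $h$ meets a line of large slope, we see that $h-Ct$ is nonincreasing. Applying (b) again at the points of differentiability of $h$, we get
\begin{equation}\label{SLIDE}
h(t_2)-h(t_1)\le\int_{t_1}^{t_2}h',\qquad h'\le\partial_t\varphi-|\nabla\varphi|\,H_{E_t}\quad\text{at the maximum points, for a.e. }t.
\end{equation}
If the assumptions hold only while $h$ lies in an interval, the same applies to the corresponding truncation of $h$.

For example, take $\varphi=-|x-z|$ with $B_R(z)\subseteq\Omega$. We find $C_0\ge1$ such that
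\begin{equation}\label{BALL}
\min\{\dist(z,E_t),R\}^\sigma+C_0t\quad\text{is nondecreasing.}
\end{equation}
The next result is a parabolic density estimate; see~\cite{KT} for the static case.

\begin{lemma}\label{CLEAR}
For every $\kappa>0$ there exists $\theta>0$ with the following property. Let $E$ be a subsolution in $B_8\times I$, with $J:=[-1/C_0,0]\subset I$. Assume that $|E_t\cap B_8|\le\theta$ for $t$ in a subset of $J$ of measure at least $\kappa$.

Then, $E_0\cap B_1=\varnothing$.
\end{lemma}

\begin{proof}
By the weak $L^1$ maximal inequality and Fubini's Theorem, if $\theta$ is small there are $z\in B_1$ and $J'\subseteq J$ with $|J'|\ge\kappa/2$ such that, for $t\in J'$,
$$z\notin E_t\qquad\text{and}\qquad |E_t\cap B_R(z)|\le\sqrt\theta\,R^n\quad\text{for all }R\le6.$$
Let $r(t):=\dist(z,E_t)$ and suppose that $r(0)<2$. By~\eqref{BALL}, $r<3$ in $J$. Let $t\in J'$ and let $x\in E_t$ be closest to $z$. If $\ell:=C\theta^{1/(2n)}r$, at least a quarter of $B_\ell(x)$ lies outside $E_t\cup B_r(z)$. Comparing $E_t$ with the complement of $B_r(z)$, we obtain $H_{E_t}(x)\ge c\ell^{-s}-Cr^{-s}$.

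Thus $(r^\sigma)'\ge c\theta^{-s/(2n)}-C$ almost everywhere in $J'$, by~\eqref{SLIDE}. Together with~\eqref{BALL}, this gives $2^\sigma\ge c\kappa\theta^{-s/(2n)}-C$, which is false for small $\theta$. Hence $r(0)\ge2$.
\end{proof}

To write the equation for graphs, we split $K=K_0+K_1$ with $K_0(z):=\zeta(z')\widetilde\zeta(z_n)K(z)$. Here $\zeta$ and $\widetilde\zeta$ are even smooth cut-off functions with small supports, equal to $1$ near the origin, and $\widetilde\zeta(z_n)=1$ whenever $\zeta(z')\neq0$ and $|z_n|\le2|z'|$. For $\psi:\R^{n-1}\to\R$ we set
\begin{equation}\label{NN}
\mathcal N(\psi)(x):=\int_{\R^{n-1}}\zeta(y)\,\frac{\delta_y^2\psi(x)}{|y|^{n+s}}\,
\Gamma\left(\frac{\psi(x)-\psi(x-y)}{|y|},\frac{\psi(x+y)-\psi(x)}{|y|}\right)dy,
\end{equation}
where
$$\delta^2_y\psi(x):=2\psi(x)-\psi(x+y)-\psi(x-y),\qquad \Gamma(a,b):=\int_0^1\big(1+(\tau a+(1-\tau)b)^2\big)^{-\frac{n+s}2}d\tau.$$
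Integrating first in the vertical variable, one sees that $\mathcal N(v)$ is the contribution of $K_0$ to the curvature of the subgraph of $v$, if $|\nabla v|\le2$. So, with $W(p):=\sqrt{1+|p|^2}$, the law of motion reads
\begin{equation}\label{GRAPH}
\partial_tv=-W(\nabla v)\big(\mathcal N(v)+f\big),\qquad f(x',t):=(\tchi_{E_t}*K_1)(x',v(x',t)).
\end{equation}

\begin{proposition}\label{FLAT}
There exists $\e_1>0$ such that the following holds. Let $(E,F)$ be a flow in $Q_1$ with $E\cap Q_1\subseteq\{x_n\le\e_1\}$ and $F\cap Q_1\subseteq\{x_n\ge-\e_1\}$.

Then, in $Q_{1/4}$, the sets $E$ and $F$ are the closed subgraph and supergraph of a function $v$ which solves~\eqref{GRAPH} for almost every $t$. Moreover, $v$ and its derivatives in $x'$ are Lipschitz in $(x',t)$, with bounds depending only on $n$, $s$ and the order of the derivative.
\end{proposition}

The proof is in Appendix~\ref{APP}. Lemma~\ref{CLEAR} allows us to weaken the assumption. Let
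$$\fl(G,B_r(x)):=r^{-n}\min\big\{|(G\triangle\Pi)\cap B_r(x)|:\ \Pi\text{ is a half-space}\big\}.$$

\begin{corollary}\label{CRIT}
There exists $\e_2>0$ such that the following holds. Let $(E,F)$ be a flow in $Q_1$ with $0\in E\cap F$. If $\fl(E_t,B_1)\le\e_2$ for all $t\in(-1,0)$ outside a set of measure at most $\e_2$, then the origin is regular.
\end{corollary}

\begin{proof}
Let $r$ be small, $\ell:=r^\sigma$ and $t_*:=-r^\sigma$. Fix a finite $\ell/2$-net of pairs $(e,b)\in\partial B_1\times[-1,1]$. If $\e_2$ is small, there is one such pair for which
$$|E_t\cap B_1\cap\{x\cdot e>b+\ell\}|+|F_t\cap B_1\cap\{x\cdot e<b-\ell\}|\le\e_2$$
for $t$ in a subset of $(t_*-\ell^\sigma/C_0,t_*)$ whose measure is bounded below in terms of $r$. For $\e_2$ small, Lemma~\ref{CLEAR} at scale $\ell$ gives $E_{t_*}\cap B_{3/4}\subseteq\{x\cdot e\le b+9\ell\}$. By~\eqref{BALL}, used with balls of radius $1/8$, we infer that $E\cap Q_r\subseteq\{x\cdot e\le b+Cr^\sigma\}$. Similarly, $F\cap Q_r\subseteq\{x\cdot e\ge b-Cr^\sigma\}$. In particular $|b|\le Cr^\sigma$, and Proposition~\ref{FLAT} applies in $Q_r$ as soon as $Cr^s\le\e_1$.
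\end{proof}

We also need that a set which is almost ordered with its translations is almost flat, in the spirit of~\cite{SV,CSeV}.

\begin{lemma}\label{MONO}
For every $\e>0$ there exists $c>0$ such that $\fl(G,B_1)\ge\e$ implies
$$\int_{B_1}\big|(G\setminus(G+h))\cap B_2\big|\,\big|((G+h)\setminus G)\cap B_2\big|\,dh\ge c.$$
\end{lemma}

\begin{proof}
Suppose that the integral tends to zero along a sequence $G_k$ with $\fl(G_k,B_1)\ge\e$. The two factors differ by at most $C|h|$, so their sum is at most $C|h|$ plus twice the square root of their product. Thus $\chi_{G_k}$ is within $C\delta+o(1)$ in $L^1(B_2)$ of its mollification at scale $\delta$, and a subsequence converges in $L^1(B_2)$ to some $\chi_G$.

For every small $h$, the sets $G$ and $G+h$ are ordered in $B_{3/2}$, up to null sets. Hence each directional derivative of a mollification $g$ of $\chi_G$ has a constant sign in $B_1$. This forces $\nabla g(B_1)$ to lie on a half-line, so $\{g>1/2\}$ agrees with a half-space in $B_1$. Therefore $\fl(G,B_1)=0$, a contradiction.
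\end{proof}

\section{A geometric Harnack Inequality for the distance}\label{GEO}

To localize a comparison argument, one moves a set by a diffeomorphism instead of a translation. The resulting error in the curvature is singular, and it is large where the set is far from a half-space. In this section we show that, at such points, the comparison also produces a larger term with a favorable sign.

We start with a standard estimate. Let $\mathcal C_r:=\{|x'|<r,\ |x_n|<r\}$, and let $G$ have locally finite perimeter, with outer normal $\nu$. Then
\begin{equation}\label{EXC}
\min_{|b|\le r}\big|(G\triangle\{x_n<b\})\cap\mathcal C_r\big|\le Cr^n\sqrt{\mathcal X},\qquad \mathcal X:=r^{1-n}\int_{\partial^*G\cap\mathcal C_r}(1-\nu_n)\,d\Ha^{n-1}.
\end{equation}
To check it, we may take $r=1$ and $\mathcal X\le1$. The integral of $\nu_n$ is bounded by the Divergence Theorem, so the perimeter of $G$ in $\mathcal C_1$ is bounded, and $\int|\nu'|\le C\sqrt{\mathcal X}$. By the Poincar\'e Inequality on horizontal slices, $\chi_G$ is within $C\sqrt{\mathcal X}$ in $L^1$ of its horizontal average $a(x_n)$. The positive variation of $a$ is at most $C\mathcal X$, so $a$ is within $C\mathcal X$ of a nonincreasing function $\widetilde a$. The set $\{\widetilde a>1/2\}$ gives~\eqref{EXC}.

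\begin{lemma}\label{GAP}
Let $G$ be a closed set with an exterior tangent ball at $0\in G$, with outer normal $e$, and let $\Pi:=\{x\cdot e<0\}$. Assume that
$$(G\cap\overline{B_R})+B_d(-de)\subseteq G\cup N$$
for some $R$, $d>0$ and some set $N$ with $\G:=\int_NK<+\infty$.

Then,
$$\int_{G\triangle\Pi}K\le C\Big(R^{-s}+\G+(\G/d)^{s/\sigma}\Big).$$
\end{lemma}

\begin{proof}
Let $e=e_n$ and $G_\tau:=(G\cap\overline{B_R})+B_\tau(-\tau e)$, for $\tau\in(0,d)$. In $B_R$, up to null sets, $G\subseteq G_\tau\subseteq G\cup N$. Since $G_\tau$ is a translated parallel set, the coarea formula shows that, for $0\le\xi\in C^\infty_c(B_R)$, the function $\tau\mapsto\int_{G_\tau}\xi$ is absolutely continuous, and
$$\frac d{d\tau}\int_{G_\tau}\xi\ge\int_{\partial^*G_\tau}(1-\nu_n)\,\xi\,d\Ha^{n-1}\qquad\text{for a.e. }\tau.$$
We integrate in $\tau$ and let $\xi\nearrow K$. This gives a value of $\tau$ for which
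$$\int_{\partial^*G_\tau\cap B_R}(1-\nu_n)K\,d\Ha^{n-1}\le\G/d.$$

Let $r_*:=c_*\min\{R,(d/\G)^{1/\sigma}\}$, with $c_*$ small, and $r_j:=2^{-j}r_*$. By~\eqref{EXC}, there are $b_j\in[-r_j,r_j]$ with
$$\big|(G_\tau\triangle\{x_n<b_j\})\cap\mathcal C_{r_j}\big|\le\e_jr_j^n,\qquad\e_j:=C(c_*2^{-j})^{\sigma/2}.$$
We have $b_j=o(r_j)$, because $G_\tau\supseteq B_\tau(-\tau e)$, the set $G$ has an exterior ball, and $|N\cap B_r|\le\G r^{n+s}$. Also, if $|b_{j+1}|\le r_{j+1}/2$, comparing two consecutive cylinders gives $|b_j-b_{j+1}|\le C\e_jr_j$. By downward induction from a large index, this holds for all $j\ge0$ if $c_*$ is small, and then $|b_j|\le C\e_jr_j$. Since $\sigma/2>s$, we conclude that
$$\int_{G_\tau\triangle\Pi}K\le Cr_*^{-s}+C\sum_{j\ge0}\e_jr_j^{-s}\le Cr_*^{-s}.$$
The claim follows, since $G\triangle G_\tau\subseteq N\cup B_R^c$ up to a null set.
\end{proof}

\begin{proposition}\label{KEY}
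There exists $\kappa_0>0$ such that the following holds. Let $E$, $F$ be disjoint subsolutions in $\Omega\times I$, let $t_1<t_0$ belong to $I$, and let $0\le\phi\in C^2(\R^n\times[t_1,t_0])$ satisfy $|\nabla\phi|+|D^2\phi|\le\kappa\le\kappa_0$. Assume that
$$|x-y|\ge\phi(x,t)\qquad\text{for all }t\in[t_1,t_0],\ x\in E_t,\ y\in F_t,$$
with equality at $(x_0,y_0,t_0)$, where $x_0$, $y_0\in\Omega$. Set
$$d:=|y_0-x_0|,\qquad e:=\frac{y_0-x_0}d,\qquad\Phi(x):=x+\phi(x,t_0)e,$$
$$G:=\Phi(E_{t_0})-y_0,\qquad N:=\R^n\setminus\big(G\cup(F_{t_0}-y_0)\big),\qquad\Pi:=\{x\cdot e<0\}.$$
Then,
\begin{align}
\G:=\int_NK&\le\partial_t\phi(x_0,t_0)+C\kappa,\label{K1}\\
\mathcal S:=\int_{G\triangle\Pi}K&\le C\Big((\kappa/d)^{s/2}+\G+(\G/d)^{s/\sigma}\Big).\label{K2}
\end{align}
\end{proposition}

\begin{proof}
Let $p:=\nabla\phi(x_0,t_0)$. We first claim that
\begin{equation}\label{SUM}
|e+p|\,H_{E_{t_0}}(x_0)+H_{F_{t_0}}(y_0)\le\partial_t\phi(x_0,t_0).
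\end{equation}
Indeed, we minimize
$$|x-y|-\phi(x,t)+|x-x_0|^4+|y-y_0|^4+(t-t_0)^2+j(t-t')^2$$
among $(x,t)\in E$ and $(y,t')\in F$ with $t$, $t'\in[t_1,t_0]$. As $j\to+\infty$, the minimizers converge to $(x_0,t_0)$ and $(y_0,t_0)$. We apply (b) to each set and add the two inequalities, so that the terms $\pm2j(t-t')$ cancel. Since $d>0$, the exterior balls have a fixed radius, and~\eqref{LSC} gives~\eqref{SUM}. In particular, both curvatures are finite.

The set $E_{t_0}$ has an exterior ball at $x_0$ with normal parallel to $e+p=D\Phi(x_0)^Te$. Hence $G$ has an exterior ball at $0$ with normal $e$, and the finiteness of $H_{E_{t_0}}(x_0)$ gives $\mathcal S<+\infty$. For $\theta\in(0,1)$, the image of $E_{t_0}$ under $x\mapsto x+\theta\phi e$ does not meet $F_{t_0}$. Letting $\theta\nearrow1$, we see that $|\Phi(E_{t_0})\cap F_{t_0}|=0$. Therefore
\begin{equation}\label{HF}
H_{F_{t_0}}(y_0)=2\G-H_G(0),\qquad |H_G(0)|\le2\mathcal S.
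\end{equation}

Next we change variables by $\Phi$ in the integral defining $H_{E_{t_0}}(x_0)$. With $A:=D\Phi(x_0)^{-1}$, the kernel becomes
$$K(Az)\det A+O\big(\kappa\min\{|z|,1\}K(z)\big).$$
The first term is even and differs from $K(z)$ by at most $C|p|K(z)$. The second has integral $O(\kappa)$. Since an even kernel has zero principal value against $\tchi_\Pi$, we get
$$|H_{E_{t_0}}(x_0)-H_G(0)|\le C|p|\mathcal S+C\kappa.$$
Combining this with~\eqref{SUM} and~\eqref{HF},
\begin{equation}\label{PRE}
2\G\le\partial_t\phi(x_0,t_0)+C|p|\mathcal S+C\kappa.
\end{equation}

Since $\phi\ge0$, we have $|p|^2\le2\kappa d$. Hence $\phi(\cdot,t_0)\ge d/2$ in $B_{2R}(x_0)$, with $R:=c\sqrt{d/\kappa}$. For $x\in E_{t_0}\cap B_{2R}(x_0)$, the ball $\Phi(x)+B_{d/2}(-de/2)$ is contained in $B_{\phi(x,t_0)}(x)$, which does not meet $F_{t_0}$. So Lemma~\ref{GAP} applies and gives~\eqref{K2}.

Finally, $|p|\le C\kappa^{1-\tau}d^\tau$ for every $\tau\in[0,1/2]$. We use this with $\tau=s/2$, $0$ and $s/\sigma$ in the three terms of~\eqref{K2}, finding that
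$$|p|\mathcal S\le C\big(\kappa+\kappa\G+\kappa^{1/\sigma}\G^{s/\sigma}\big).$$
By Young's Inequality, if $\kappa_0$ is small the term $C|p|\mathcal S$ in~\eqref{PRE} is at most $\G+C\kappa$. This proves~\eqref{K1}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{HAR}]
Let $g>0$ be the infimum in the statement. Take $\eta\in C^\infty_c(B_{3/2},[0,1])$ with $\eta=1$ in $B_1$, and $\phi(x,t):=\delta g(t+1)\eta(x)$, with $\delta$ small.

Suppose that $|x-y|\le\phi(x,t)$ for some $t\in[-1,0]$, $x\in E_t$ and $y\in F_t$. By compactness there is a first such time $t_0$, and $t_0>-1$ because $E$ and $F$ are disjoint. By~(a), the assumptions of Proposition~\ref{KEY} hold at $t_0$, and so $\G\le C\delta g$. On the other hand, replacing $E_{t_0}$ with $\Phi(E_{t_0})$ changes the integral of $\omega$ by at most $C\delta g$, so $\G\ge c(g-C\delta g)$. For small $\delta$ this is a contradiction. Hence $\dist(E_0\cap B_1,F_0)\ge\delta g$.
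\end{proof}

\section{An integral bound for the curvature of the level sets}\label{INT}

By Sard's Theorem, almost every $\lambda$ is interior to a compact interval of regular values of $u_0$. Truncating $u$ at the endpoints and applying an affine map, we reduce Theorem~\ref{MAIN} to the levels $\lambda\in(0,1)$ and to the following situation:
\begin{equation}\label{ADM}
\begin{split}
&\text{$u_0:\R^n\to[0,1]$ is Lipschitz and compactly supported, and the sets $\{u_0>\lambda\}$,}\\
&\text{$\lambda\in(0,1)$, are smooth, with interior and exterior tangent balls of a fixed radius.}
\end{split}
\end{equation}
From now on we assume~\eqref{ADM}, and constants may depend on $u_0$. Comparison with balls gives $|u(\cdot,t)-u_0|\le Ct$. Then, by comparison with translations of $u$,
\begin{equation}\label{LIP}
|\partial_tu|+|\nabla u|\le L
\end{equation}
for some $L\ge1$. We consider the convex functional
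$$\F(v):=\frac12\iint|v(x)-v(y)|K(x-y)\,dx\,dy=\int_\R P(\{v>\lambda\})\,d\lambda.$$
The next lemma is a nonlocal, weak form of the $L^1$ bound for the mean curvature found by Evans and Spruck~\cite{ES}. Its proof uses the truncations of the theory of completely accretive operators~\cite{BC}.

\begin{lemma}\label{SLOPE}
There exists $M>0$ such that, for all $t\ge0$ and all bounded measurable $\psi$,
\begin{equation}\label{SL}
\F(u(\cdot,t))\le\F(u(\cdot,t)+\psi)+M\|\psi\|_\infty.
\end{equation}
\end{lemma}

\begin{proof}
We begin with $t=0$. If $B$ is a ball and $G\subseteq B$, the fractional isoperimetric inequality~\cite{FS} gives $P(G)\ge P(B)|G|/|B|$. By submodularity, $P(G\cup B)\le P(G)+C|B\setminus G|$ for every set $G$ and every ball $B$ of the radius in~\eqref{ADM}. We iterate this along countably many balls that fill $G_\lambda:=\{u_0>\lambda\}$, and then argue in the same way with the complements. We obtain
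$$P(G_\lambda)\le P(G)+C|G\triangle G_\lambda|\qquad\text{for every }G.$$
In particular $P(G_\lambda)\le C$, and we use this for $\lambda\le\|\psi\|_\infty$. For larger $\lambda$ we take $G:=\{u_0+\psi>\lambda\}$, which is contained in the support of $u_0$. An integration in $\lambda$ gives~\eqref{SL} for $t=0$.

To propagate the inequality, we use the scheme of Almgren, Taylor and Wang~\cite{ATW}. By~\cite[Section~6]{CMP}, for each time step $h>0$ there is an operator $T_h$, acting on nonnegative continuous functions with compact support, such that for almost every $\lambda>0$ the set $\{T_hb>\lambda\}$ minimizes
$$G\longmapsto P(G)+\frac1h\int_{G\triangle\{b>\lambda\}}\dist(x,\partial\{b>\lambda\})\,dx,$$
and $T_h^{[t/h]}u_0\to u(\cdot,t)$ uniformly as $h\searrow0$.

Suppose that $b$ satisfies~\eqref{SL}, and let $a:=T_hb$. If $w$ lies pointwise between $a$ and $b$, then $\{w>\lambda\}\triangle\{b>\lambda\}\subseteq\{a>\lambda\}\triangle\{b>\lambda\}$, and so $\F(a)\le\F(w)$ by minimality.

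Given $\psi$, let $v:=a+\psi$, $\tau:=\|\psi\|_\infty$ and $\xi:=\max\{-\tau,\min\{\tau,v-b\}\}$. Then $v-\xi$ is the point of the interval $[v-\tau,v+\tau]\ni a$ which is closest to $b$, so it lies between $a$ and $b$. Moreover, the increment of $\xi$ between two points is the increment of $v-b$ times a number in $[0,1]$. By convexity, this gives $\F(v-\xi)+\F(b+\xi)\le\F(v)+\F(b)$. Consequently,
$$\F(a)\le\F(v-\xi)\le\F(v)+\F(b)-\F(b+\xi)\le\F(v)+M\tau.$$

Thus $\F(T_h^ju_0)\le\F(v)+M\|v-T_h^ju_0\|_\infty$ for all $j$ and all bounded $v$. The claim follows from Fatou's Lemma as $h\searrow0$.
\end{proof}

For an open set $U$, let $\mu_t(U)\ge0$ be the least constant that can replace $M$ in~\eqref{SL} for all $\psi\in C_c^\infty(U)$. It is lower semicontinuous in $t$, being a supremum of continuous functions.

\begin{corollary}\label{ALMOST}
If no point belongs to more than $m$ of the open sets $U_i$, then $\sum_i\mu_t(U_i)\le mM$.

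Moreover, if $G=\{u(\cdot,t)>\lambda\}$ and $G'\triangle G\Subset U$, then $P(G)<+\infty$ and
$$P(G)\le P(G')+\mu_t(U).$$
\end{corollary}

\begin{proof}
Write $u$ for $u(\cdot,t)$. By~\eqref{SL} and the Hahn--Banach Theorem, a linear functional on $C_c^\infty(\R^n)$ lies between the concave function $-M\|\psi\|_\infty$ and the convex function $\F(u+\psi)-\F(u)$. It is a signed measure of mass at most $M$, and its variation on $U$ is at least $\mu_t(U)$. This gives the first claim.

Let $g_\delta:=\min\{1,(u-\lambda)_+/\delta\}$. Since $g_\delta$ and $u-\delta g_\delta$ are nondecreasing functions of $u$, we have $\F(u)=\F(u-\delta g_\delta)+\delta\F(g_\delta)$. Hence $\F(g_\delta)\le M$ and $P(G)\le M$. Now let $P(G')<+\infty$ and $\psi:=\chi_{G'}-\chi_G$. By mollification, $\delta\psi$ is admissible in the definition of $\mu_t(U)$, so
$$-\delta\mu_t(U)\le\F(u+\delta\psi)-\F(u)\le\delta\big(\F(g_\delta+\psi)-\F(g_\delta)\big).$$
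As $\delta\searrow0$, the last bracket tends to $P(G')-P(G)$, since its integrand is dominated by that of $\F(\psi)$.
\end{proof}

\section{Two blow-up regimes}\label{BLOW}

We say that a sequence of flows has \emph{few singular points} if, along a subsequence, there is $C$ with the following property: for every small $\theta>0$ and all sufficiently large $k$, the singular points of the $k$th flow in $Q_2$ can be covered by $C\theta^{1-n}$ cylinders of radius $\theta$.

The first regime is handled by the translation argument of Savin and Valdinoci~\cite{SV}, in the quantitative form of~\cite{CSeV}.

\begin{lemma}\label{ONE}
Let $(E^k,F^k)$ be flows in $Q_8$. Assume that, for almost every $t$, we have $P(E^k_t)<+\infty$ and $P(E^k_t)\le P(G')+\mu^k(t)$ whenever $G'\triangle E^k_t\Subset B_8$, where $\mu^k\to0$ in $L^1(-8^\sigma,8^\sigma)$.

Then, the sequence has few singular points.
\end{lemma}

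\begin{proof}
Let $G:=E^k_t$ and $\mu:=\mu^k(t)$, and suppose first that $\mu\le1$. Comparison with $G\setminus B_6$ shows that the interactions involving $B_6$ contribute at most $C$ to $P(G)$. Let $G_h$ be the image of $G$ under $x\mapsto x+\eta(x)h$, where $\eta\in C_c^\infty(B_6)$ equals $1$ in $B_5$ and $h$ is small. A change of variables and a Taylor expansion of the kernel give
$$P(G_h)+P(G_{-h})-2P(G)\le C|h|^2.$$
So $P(G_h)\le P(G)+\mu+C|h|^2$, and
$$2\iint_{(G\setminus G_h)\times(G_h\setminus G)}K=P(G)+P(G_h)-P(G\cup G_h)-P(G\cap G_h)\le3\mu+C|h|^2.$$

Let $\{x_i\}$ be a maximal $\theta$-separated subset of $B_2$. Let $\mathcal I(t)$ be the number of indices for which $\fl(G,B_{2\theta}(x_i))\ge2^{-n}\e_2$. We integrate the last inequality over $|h|<2\theta$ and use Lemma~\ref{MONO} in each of these balls. We find that $\mathcal I(t)\le C\theta^{s-n}(\mu+\theta^2)$. If $\mu>1$, then trivially $\mathcal I(t)\le C\theta^{-n}\mu$. Therefore, for large $k$,
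$$\int_{-8^\sigma}^{8^\sigma}\mathcal I(t)\,dt\le C\theta^{2+s-n}.$$
By Corollary~\ref{CRIT}, if $(x,t)$ is singular and $x\in B_\theta(x_i)$, the index $i$ is counted for a subset of $(t-\theta^\sigma,t)$ of measure at least $\e_2\theta^\sigma$. Hence at most $C\theta^{2+s-n-\sigma}=C\theta^{1-n}$ of the cylinders $Q_\theta(x_i,j\theta^\sigma)$, $j\in\mathbb Z$, contain singular points of $Q_2$.
\end{proof}

\begin{lemma}\label{TWO}
Let $T_k\to+\infty$, and let $u_k$ be continuous functions on $\R^n\times(-T_k,T_k)$ whose closed superlevel and sublevel sets are subsolutions. Suppose that $|\partial_tu_k|\le1$ and $|\{u_k=0\}|=0$. Let
$$m_k(\tau):=\int_{\{|u_k(\cdot,0)|<\tau\}}\omega,$$
and assume that $m_k(T_k)\to0$ and $m_k(5)\ge T_k^{-C}$.

Then, the flows $(\{u_k\ge0\},\{u_k\le0\})$ have few singular points.
\end{lemma}

\begin{proof}
We pass to subsequences without relabeling. All limits are locally uniform in $t$.\smallskip

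\emph{Step 1: a layer that does not move.} The nondecreasing function $\log m_k$ grows by at most $C\log T_k$ on $[5,T_k]$. Dividing this interval into pieces of length about $\sqrt{T_k}$, we find $\ell_k\to+\infty$ and $[\tau_k-\ell_k,\tau_k+\ell_k]\subseteq[5,T_k]$ such that
$$\frac{m_k(\tau_k+\ell_k)}{m_k(\tau_k-\ell_k)}\to1\qquad\text{and}\qquad|\{u_k=\pm\tau_k\}|=0.$$
Let
$$a_k:=m_k(\tau_k)\to0,\qquad E^k:=\{u_k\ge\tau_k\},\qquad F^k:=\{u_k\le-\tau_k\},\qquad N^k:=\{|u_k|<\tau_k\}.$$
Since $|\partial_tu_k|\le1$, we have $\int_{N^k_t\triangle N^k_0}\omega=o(a_k)$. Hence the measures $a_k^{-1}\chi_{N^k_t}\,dx$ converge to a measure $\mathfrak m$ that does not depend on $t$, with $\int\omega\,d\mathfrak m\le1$. Also, all the sets between $E^k_t$ and $\{u_k(\cdot,t)\ge-\tau_k\}$ differ from $E_0^k$ by $o(1)$ in $L^1_{\rm loc}$.\smallskip

\emph{Step 2: area bounds.} By Theorem~\ref{HAR}, rescaled, for every ball $B=B_r(x)$ there is $\delta_B>0$ such that, for large $k$,
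\begin{equation}\label{SEP}
\dist(E^k_t\cap B,F^k_t)\ge\delta_Ba_k\qquad\text{and}\qquad\delta_B\ge cr^{1-n}\mathfrak m(\overline B).
\end{equation}
Thus the points of $B_{r/2}(x)$ whose distance from $E^k_0$ lies in $(0,\delta_Ba_k)$ belong to $N^k_0$. By the coarea formula, one of the corresponding parallel sets of $E_0^k$ has classical perimeter in $B_{r/2}(x)$ at most
$$\frac{|N^k_0\cap B_{r/2}(x)|}{\delta_Ba_k}\le Cr^{n-1}+o(1).$$
It follows that $E^k_t\to G$ in $L^1_{\rm loc}$, where $G$ has locally finite perimeter and
\begin{equation}\label{AREA}
\Ha^{n-1}(\partial^*G\cap B_r(x))\le Cr^{n-1}\qquad\text{for all $x$ and $r$.}
\end{equation}

Let $\Sigma$ be the support of $|D\chi_G|$. We apply Lemma~\ref{CLEAR} to $\{u_k\ge-\tau_k\}$ and $\{u_k\le\tau_k\}$. It shows that $G$ and $G^c$ both occupy a fixed fraction of every ball centered on $\Sigma$. It also shows that, on compact subsets of $\R^n\setminus\Sigma$, eventually $u_k>\tau_k$ in $G$ and $u_k<-\tau_k$ in $G^c$.

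For a small $\e_3>0$, we define
$$Z:=\{z\in\Sigma:\ \fl(G,B_r(z))\ge\e_3\text{ for all }r>0\},\qquad\Rg:=\Sigma\setminus Z.$$
The set $Z$ is closed. By the facts just recalled, near each point of $\Rg$, Proposition~\ref{FLAT} applies to the levels $0$ and $\pm\tau_k$ of $u_k$ for large $k$. These levels converge to $\Rg$ smoothly in space. Hence $\Rg=\partial^*G$ is a smooth hypersurface, and
\begin{equation}\label{ACC}
\text{the singular points of $\{u_k=0\}$ accumulate only on $Z\times\R$.}
\end{equation}
Since the limit does not move, \eqref{GRAPH} gives $H_G=0$ on $\Rg$.\smallskip

\emph{Step 3: the Jacobi inequality.} We claim that $\mathfrak m=\rho\,\Ha^{n-1}$ on $\Rg$, where $\rho$ is smooth and positive, and that
\begin{equation}\label{JAC}
\mathrm{p.v.}\int_\Rg\big(\rho(x)-\rho(y)\big)K(x-y)\,d\Ha^{n-1}_y\ge q(x)\rho(x)\qquad\text{for all }x\in\Rg,
\end{equation}
with $q(x):=\int_\Rg(1-\nu(x)\cdot\nu(y))K(x-y)\,d\Ha^{n-1}_y$. This is the Jacobi operator of~\cite{DPW}, and the argument follows the idea of~\cite{DSV}.

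Fix $x_0\in\Rg$ and take coordinates with $\nu(x_0)=e_n$. Near $x_0$, the levels $\tau_k$ and $-\tau_k$ are the graphs of $v_k$ and $v_k+a_kw_k$, and both converge to the graph of a function $v(x')$. The functions $w_k(\cdot,t)\ge0$ converge as measures to the vertical projection $w$ of $\mathfrak m$. Subtracting the two equations~\eqref{GRAPH}, we get
$$\partial_tw_k+W_k\big(\mathcal A_kw_k+b_kw_k-g_k\big)=\xi_k\cdot\nabla w_k.$$
Here $W_k\to W(\nabla v)$ smoothly in $x'$, and $\xi_k\to0$ smoothly in $x'$ because $H_G=0$. The operators $\mathcal A_k$ are symmetric and converge, on smooth functions, to
$$\mathcal Aw(x'):=2\,\mathrm{p.v.}\int\big(w(x')-w(y')\big)K_0\big(x'-y',v(x')-v(y')\big)\,dy'.$$
Moreover, with $x=(x',v(x'))$,
$$b_k\to b:=\partial_n(\tchi_G*K_1)(x)=2\int_\Rg\nu_n(y)K_1(x-y)\,d\Ha^{n-1}_y,$$
and $g_k$ is the value of $2a_k^{-1}\chi_{N^k_t}*K_1$ on the upper graph. Since $|D^jK_1|\le C_j\omega$, all the derivatives of $g_k$ in $x'$ are bounded.

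We test the equation with products of a function of $x'$ and a fixed nonnegative function of $t$ with unit integral. Since $w$ does not depend on $t$, we obtain $\mathcal Aw+bw=g$ in the sense of distributions. The function $g$ is smooth, and $g\ge2K_1*\mathfrak m$ by lower semicontinuity. As $\mathcal A$ is an elliptic pseudodifferential operator of order $\sigma$, the measure $w$ is a smooth function.

Now $\rho=w\nu_n$ and $dy'=\nu_n\,d\Ha^{n-1}$. We evaluate the equation at $x_0$, where $\rho=w$, and discard the part of $\mathfrak m$ carried by $Z$. This gives
$$\mathrm{p.v.}\int_\Rg\big(\rho(x_0)\nu_n(y)-\rho(y)\big)K(x_0-y)\,d\Ha^{n-1}_y\ge0,$$
which is~\eqref{JAC}. Finally, $\rho>0$ by~\eqref{SEP}.\smallskip

\emph{Step 4: $\rho(x)\to+\infty$ as $x\to z$, for every $z\in Z$.} Since $a_kw_k$ is a distance between a point of $E^k_t$ and a point of $F^k_t$, it suffices to prove that
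$$\rho_0:=\sup_{\delta>0}\,\liminf_{k\to+\infty}\,\inf_{|t|\le\delta}\frac{\dist(E^k_t\cap B_\delta(z),F^k_t)}{a_k}$$
is infinite. Suppose not, and note that $\rho_0>0$ by~\eqref{SEP}. Fix a small $\e>0$. We translate $z$ to the origin and dilate parabolically by $1/r$. If $r$ is small, then for large $k$, with $d_k:=\rho_0a_k/r$,
$$\dist(E^k_t\cap B_{1/\sqrt\e},F^k_t)>(1-\e/4)\,d_k\qquad\text{for }|t|\le1.$$
For $t\in[-1,1/10]$ we define
$$\phi(x,t):=d_k\Big(1+\e\big(t+\tfrac12\big)\Big)\big(1-\e|x|^2\big)_+^3.$$
If $t=-1$ or $|x|\ge1$, then $\phi<(1-\e/4)d_k$. So $|x-y|>\phi(x,t)$ for all such $x\in E^k_t$ and all $y\in F^k_t$. However $\phi(0,0)=(1+\e/2)d_k$, so by the definition of $\rho_0$ this inequality fails somewhere for infinitely many $k$.

At the first time of failure, Proposition~\ref{KEY} applies with $|x_0|<1$, $d\in[d_k/2,2d_k]$ and $\kappa=C\sqrt\e\,d_k$. By~\eqref{K1}, we have $\G\le C\sqrt\e\,d_k$. Then~\eqref{K2} gives $\mathcal S\le C\e^{s/4}+o(1)$. The maps $\Phi$ tend to the identity in $C^1$, so in the limit, and in the original variables,
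$$\fl(G,B_r(z))\le C\e^{s/4}.$$
For small $\e$ this contradicts $z\in Z$.\smallskip

\emph{Step 5: conclusion.} For functions on $\Rg$, let
$$\mathcal E(f,g):=\frac12\iint_{\Rg\times\Rg}(f(x)-f(y))(g(x)-g(y))K(x-y)\,d\Ha^{n-1}_x\,d\Ha^{n-1}_y.$$
Take $\eta\in C_c^\infty(B_5)$ with $\eta=1$ in $B_4$. By~\eqref{AREA}, $\mathcal E(\eta,\eta)\le C$. For $\Lambda>0$, let $f:=(1-\rho/\Lambda)_+$. By Step~4, the Lipschitz function $\psi:=\eta f$ has compact support in $\Rg$.

Testing~\eqref{JAC} with $\eta^2f$ gives $\mathcal E(1-\rho/\Lambda,\eta^2f)\le0$. Also $\mathcal E((\rho/\Lambda-1)_+,\eta^2f)\le0$, since these two functions are nonnegative and their product vanishes. Adding, $\mathcal E(f,\eta^2f)\le0$, and thus
$$\mathcal E(\psi,\psi)=\mathcal E(f,\eta^2f)+\frac12\iint_{\Rg\times\Rg}f(x)f(y)(\eta(x)-\eta(y))^2K(x-y)\le\mathcal E(\eta,\eta).$$
Next we test~\eqref{JAC} with $\psi^2/\rho$ and use the elementary inequality
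$$\big(\rho(x)-\rho(y)\big)\left(\frac{\psi^2(x)}{\rho(x)}-\frac{\psi^2(y)}{\rho(y)}\right)\le\big(\psi(x)-\psi(y)\big)^2.$$
We obtain $\int_\Rg q\psi^2\le\mathcal E(\psi,\psi)\le C$. Letting $\Lambda\to+\infty$,
\begin{equation}\label{STAB}
\int_{\Rg\cap B_4}q\,d\Ha^{n-1}\le C.
\end{equation}

If $z\in Z$, then~\eqref{EXC} gives $\int_{\Rg\cap B_{2\theta}(z)}(1-\nu\cdot e)\,d\Ha^{n-1}\ge c\theta^{n-1}$ for every unit vector $e$. Hence $\Rg\cap B_{2\theta}(z)$ has area at least $c\theta^{n-1}$, and $q\ge c\theta^{-\sigma}$ on it. By~\eqref{STAB}, the set $Z\cap B_3$ can be covered by $C\theta^{\sigma+1-n}$ balls of radius $\theta$. So $(Z\times\R)\cap\overline{Q_2}$ can be covered by $C\theta^{1-n}$ open cylinders of radius $\theta$, and the claim follows from~\eqref{ACC}.
\end{proof}

\section{Completion of the proof of Theorem~\ref{MAIN}}\label{END}

\begin{proof}[Proof of Theorem~\ref{MAIN}]
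We assume~\eqref{ADM}. Fix a compact set $\mathcal U\subset\R^n\times(0,+\infty)$, a small $\e>0$, and $\beta:=n-s+4\e$. In this proof, $\Ha^\beta$ and $\Ha^\beta_\infty$ are the parabolic Hausdorff measure and content. It suffices to show that $\Ha^\beta(S^\lambda\cap\mathcal U)=0$ for almost every $\lambda\in(0,1)$.

For each small dyadic $r$, choose a maximal $r$-separated subset $\mathcal U_r$ of $\mathcal U$. For $X=(x,t)\in\mathcal U_r$, we set
$$\mathcal D(X,r):=\frac1{r^{n+1}}\int_{t-(8r)^\sigma}^{t+(8r)^\sigma}\mu_{t'}(B_{8r}(x))\,dt',\qquad
\mathcal W_\lambda(X,r):=\int_{\{y:\ |u(x+ry,t)-\lambda|<r^{\sigma-\e}\}}\omega(y)\,dy.$$
By Corollary~\ref{ALMOST} and Fubini's Theorem,
$$\sum_{X\in\mathcal U_r}\mathcal D(X,r)\le Cr^{-n-1}\qquad\text{and}\qquad\int_\R\mathcal W_\lambda(X,r)\,d\lambda\le Cr^{\sigma-\e}.$$
We say that $Q_{2r}(X)$ is \emph{bad} for $\lambda$ if both $\mathcal D(X,r)\ge r^\e$ and $\mathcal W_\lambda(X,r)\ge r^\e$. The number $\mathcal B_\lambda(r)$ of bad cylinders satisfies
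$$\int_0^1\mathcal B_\lambda(r)\,d\lambda\le Cr^{-n-1-\e}\,r^{\sigma-2\e}=Cr^{\e-\beta}.$$
Hence $\sum_r\mathcal B_\lambda(r)r^\beta<+\infty$ for almost every $\lambda$. We fix such a level, with $|\{u=\lambda\}|=0$. The points lying in infinitely many bad cylinders form an $\Ha^\beta$-null set. Let $S$ be the set of the remaining points of $S^\lambda\cap\mathcal U$.

Suppose, by contradiction, that $\Ha^\beta(S)>0$. At $\Ha^\beta$-almost every point of $S$, the upper density of $S$ with respect to $\Ha^\beta_\infty$ is positive, see~\cite[2.10.19]{Fed}. So there are dyadic radii $r_k\to0$ and points $X_k=(x_k,t_k)\in\mathcal U_{r_k}$ such that $Q_{2r_k}(X_k)$ is not bad and
\begin{equation}\label{DENS}
\Ha^\beta_\infty\big(S^\lambda\cap Q_{2r_k}(X_k)\big)\ge cr_k^\beta.
\end{equation}
We define
$$u_k(y,t):=\frac{u(x_k+r_ky,t_k+r_k^\sigma t)-\lambda}{Lr_k^\sigma},$$
and we claim that the flows $(\{u_k\ge0\},\{u_k\le0\})$ have few singular points. Up to a subsequence, one of the following two cases occurs.

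If $\mathcal D(X_k,r_k)\to0$, we apply Lemma~\ref{ONE} with $\mu^k(t):=r_k^{s-n}\mu_{t_k+r_k^\sigma t}(B_{8r_k}(x_k))$. Its assumptions hold by Corollary~\ref{ALMOST}.

If $\mathcal W_\lambda(X_k,r_k)\to0$, we apply Lemma~\ref{TWO} with $T_k:=r_k^{-\e}/L$. Indeed, $m_k(T_k)=\mathcal W_\lambda(X_k,r_k)$. By~\eqref{LIP}, $|\partial_tu_k|\le1$ and $|\nabla u_k|\le r_k^{-s}$. Since $u_k$ vanishes somewhere in $Q_2$, we also have $m_k(5)\ge cr_k^{ns}\ge T_k^{-C}$.

This proves the claim. From~\eqref{DENS} we then get $c\le C\theta^{\beta+1-n}$ for every small $\theta$. This is impossible, since $\beta>n-1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{COR}]
The evolution of a level set depends only on its initial position and on the two phases, see~\cite{Imb}. If $x\cdot\nu>0$, we choose $u_0$ as in~\eqref{ADM} whose superlevel sets are dilations of $G$. Every level then evolves as a parabolic rescaling of the flow of $\partial G$, and Theorem~\ref{MAIN}, which we proved under~\eqref{ADM}, applies to one of them.

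If $H_G>0$, by~\cite{JL} there is a smooth flow $G_t$ for a short time, and $H_{G_t}>0$ by continuity. The hypersurfaces $\partial G_t$ are thus the level sets of a smooth function $T$ with nonzero gradient. If $g$ is smooth and monotone, with $g'$ supported in a compact interval of small positive times, then $g(T(x)-t)$ solves~\eqref{LS} classically for a short time. So $G_t$ agrees with the level set flow. We now take as $u_0$ a normalized truncation of $T$. Every level evolves as a time translation of the flow of $\partial G$, and we conclude as before.
\end{proof}

Finally, we check that $n-s$ cannot be replaced by a number smaller than $n-1$. Let $u_0$ be smooth and radial, and suppose that, for an interval of levels, $\{u_0\ge\lambda\}$ is an annulus with nonempty interior contained in $\{||x|-1|\le\ell^\sigma\}$. By comparison with balls, $\{u(\cdot,t)\ge\lambda\}\subseteq\{||x|-1|\le C\ell^\sigma\}$ for $t\le\ell^\sigma$. This set has density at most $C\ell^s$ in balls of radius $8\ell$. So, if $\ell$ is small, it disappears before time $\ell^\sigma$, by Lemma~\ref{CLEAR}. Its last nonempty slice is radial, hence contains a sphere, and all the points of that slice are singular.

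\begin{appendix}

\section{Flat flows are smooth}\label{APP}

Here we prove Proposition~\ref{FLAT}. The first step adapts the improvement of flatness of~\cite{CRS}, with a time-dependent barrier in the spirit of~\cite{Sil}. We fix $\alpha\in(0,s)$ so close to $s$ that
\begin{equation}\label{ALPHA}
\frac{1+3\alpha/2}{1+\alpha/4}>\sigma.
\end{equation}
This is possible because the inequality holds for $\alpha=s$. We also fix a smooth $\chi:\R^{n-1}\to[0,1]$ with $\chi=0$ in $B_{1/2}$ and $\chi=1$ outside $B_{3/4}$. For $p\in\R^{n-1}$, let
$$\mathcal L_p\psi(x):=W(p)\int_{\R^{n-1}}\frac{\delta^2_y\psi(x)}{|y|^{n+s}}\,\Gamma\left(\frac{p\cdot y}{|y|},\frac{p\cdot y}{|y|}\right)dy.$$
Thus $\mathcal L_0$ is a positive multiple of $(-\Delta)^{\sigma/2}$.\smallskip

\emph{Step 1: improvement of flatness.} We say that a flow is $a$-flat in $Q_r$ if $E\cap Q_r\subseteq\{x\cdot e\le ar\}$ and $F\cap Q_r\subseteq\{x\cdot e\ge-ar\}$ for some unit vector $e$. We claim that there is $k_0$ with the following property. If $k\ge k_0$, $0\in E\cap F$, and the flow is $2^{-j\alpha}$-flat in $Q_{2^{-j}}$ for $j=0,\dots,k$, then the same holds for $j=k+1$.

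Suppose that this fails along a sequence $k\to+\infty$. We rescale $Q_{2^{-k}}$ to $Q_1$, rotate the last direction to $e_n$, and set $a:=2^{-k\alpha}$. Consecutive directions differ by at most a constant times the flatness. Hence the rescaled flows satisfy
\begin{equation}\label{GROW}
x_n\le Ca\big(1+|x|+|t|^{1/\sigma}\big)^{1+\alpha}\qquad\text{on }E^k,
\end{equation}
and symmetrically on $F^k$. For bounded $t$, the set $E^k_t$ is therefore contained in the union of $\{x_n\le Ca(1+|x'|)^{1+\alpha}\}$ and $\{|x|\ge ca^{-1/\alpha}\}$. The second set contributes $O(a^{s/\alpha})=o(a)$ to the curvature.

After the dilation $x_n\mapsto x_n/a$, and along a subsequence, $E^k$ and $F^k$ converge locally in the Hausdorff sense. Let $w^+(x',t)$ be the top of the first limit and $w^-(x',t)$ the bottom of the second. Then $w^-\le w^+$. To prove equality we use the average height
$$\overline w_k(x',t):=a^{-1}\Big(\big|\{x_n\in(-1,1):(x,t)\in E^k\}\big|-1\Big).$$

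Fix $(x_0',t_0)$ and $\delta>0$, and let $m:=w^+(x'_0,t_0)+\delta$. For large $k$, we have $x_n\le am$ on $E^k\cap\{|x_n|\le1\}$ over a fixed neighborhood of $(x'_0,t_0)$. For small $r$, let $h(t)\le m$ be the maximum of
$$x_n/a-4\delta\chi\big((x'-x_0')/r\big)$$
on $E^k_t\cap\{|x'-x'_0|\le r,\ |x_n|\le1\}$. While $h>m-4\delta$, the maximum is attained where $|x'-x_0'|\le3r/4$, and $E^k_t$ lies below the graph of $a(h+4\delta\chi)$ over the whole fixed neighborhood.

The curvature of this graph is at least $-Ca\delta r^{-\sigma}$. By~\eqref{GROW} and $\alpha<s$, the region outside the neighborhood contributes at least $-C_\delta a$, which is negligible for small $r$. The volume between $E^k_t$ and the graph gives a positive contribution. So~\eqref{SLIDE} yields
$$h'\le C_1\delta r^{-\sigma}-cr^{-n-s}\int_{B_r(x_0')}\big(h+4\delta\chi-\overline w_k\big)\,dx',$$
and the integrand is nonnegative. There are times $t_k\to t_0$ with $h(t_k)\ge m-2\delta$. Hence $h\ge m-3\delta$ in $[t_k-r^\sigma/C_1,t_k]$. Integrating over this interval, we find that the average of $\overline w_k$ on $B_r(x_0')\times(t_0-r^\sigma/C_1,t_0)$ is at least $w^+(x_0',t_0)-C\delta-o(1)$.

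Since $|E^k\cap F^k|=0$, the same argument for $F^k$ shows that this average is at most $w^-(x_0',t_0)+C\delta+o(1)$. As $\delta$ is arbitrary, $w:=w^+=w^-$ is continuous, and $w(0)=0$.

We now test $E^k$ and $F^k$ with graphs $x_n=a\psi(x',t)$, divide by $a$, and pass to the limit, using~\eqref{NN} and~\eqref{GROW}. We see that $w$ is a viscosity solution of $\partial_tw+\mathcal L_0w=0$ in $\R^{n-1}\times\R$, with $|w|\le C(1+|x'|+|t|^{1/\sigma})^{1+\alpha}$. Comparison holds in this class, by the barrier $(1+|x'|^2)^{b/2}+Ct$ with $1+\alpha<b<\sigma$. Hence $w(\cdot,t)=e^{-T\mathcal L_0}w(\cdot,t-T)$, and locally $|D^2w|\le CT^{(\alpha-1)/\sigma}$ for large $T$. So $w$ is affine in $x'$, then independent of $t$, and $w=p\cdot x'$. This gives the desired flatness in $Q_{1/2}$ for large $k$, a contradiction.

If $\e_1$ is small, the claim can be iterated in $Q_{1/2}(X)$ for every $X\in E\cap F\cap Q_{1/2}$. Thus $E$ and $F$ are there the subgraph and supergraph of a function $v$, with small gradient, and
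\begin{equation}\label{C1A}
|v(x,t)-v(x_0,t_0)-\nabla v(x_0,t_0)\cdot(x-x_0)|\le C\big(|x-x_0|+|t-t_0|^{1/\sigma}\big)^{1+\alpha}.
\end{equation}
Here and below, $x$ denotes a point of $\R^{n-1}$.\smallskip

\emph{Step 2: $v$ is a classical solution.} We translate an interior point to $(0,0)$ and let $p:=\nabla v(0,0)$. We extend $v(\cdot,0)$ to a bounded $C^{1,\alpha}$ function $v_0$, and set $\overline v:=e^{-t\mathcal L_p}v_0$. By the scaling of the heat kernel, $[\nabla\overline v]_{C^\alpha}\le C$ and
$$|\overline v-v_0|\le Ct^{\frac{1+\alpha}\sigma},\qquad|\nabla\overline v-\nabla v_0|\le Ct^{\frac\alpha\sigma},\qquad|D^2\overline v|\le Ct^{\frac{\alpha-1}\sigma},\qquad\int\frac{|\delta_y^2\overline v|}{|y|^{n+s}}\,dy\le Ct^{\frac{\alpha-s}\sigma}.$$
Let $R$ be small and $\ell:=\sqrt R$. We claim that, for a constant $c_0$ depending on $R$,
\begin{equation}\label{RES}
\big|W(\nabla\overline v)\mathcal N(\overline v)-\mathcal L_p\overline v-c_0\big|\le C\ell^\alpha t^{\frac{\alpha-s}\sigma}\qquad\text{for }|x|\le\ell,\ 0<t\le R^\sigma.
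\end{equation}
Indeed, the difference of the two operators has the form $\int\delta^2_y\overline v\;\Xi\,|y|^{-n-s}\,dy$, where $|\Xi|\le C\min\{\ell+|y|,1\}^\alpha$. This settles the region $|y|\le\ell$. For $|y|>\ell$, the factors $\delta_y^2\overline v$ and $\Xi$ differ from their values at $(x,t)=(0,0)$ by at most $C\ell\min\{|y|,1\}^\alpha$ and $C\ell^\alpha$, respectively. So this part of the integral is constant up to an error $C\ell^{2\alpha-s}\le C\ell^\alpha t^{(\alpha-s)/\sigma}$.

By~\eqref{C1A}, $|v-\overline v|\le CR^{1+\alpha}$ for $t\le R^\sigma$. Let $\psi:=\overline v+C_2R^{1+\alpha}\chi(x/\ell)$. If $C_2$ is large, the maximum $h(t)$ of $v-\psi$ over a fixed ball is attained in $B_\ell$. Replacing $\overline v$ with $\psi$ changes $W\mathcal N$ by at most $CR^{1+\alpha}\ell^{-\sigma}+C\ell^\alpha t^{(\alpha-s)/\sigma}$. The function $f$ in~\eqref{GRAPH} is bounded and Lipschitz in $x$. Hence~\eqref{SLIDE} and~\eqref{RES} give
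$$h'\le-c_0-W(p)f(0,t)+C\ell^\alpha t^{\frac{\alpha-s}\sigma}+CR^{1+\alpha}\ell^{-\sigma}.$$
The set $F$ gives the opposite bound with the same $f$, because $\tchi_{F_t}=-\tchi_{E_t}$ for almost every $t$. After integration, the oscillation of $(v-\overline v)(\cdot,R^\sigma)$ in $B_{\ell/2}$ is at most $CR^{1+3\alpha/2}$. Therefore, for $|y|=R^{1+\alpha/4}$,
$$|\delta^2_yv(0,R^\sigma)|\le C|y|^2R^{\alpha-1}+CR^{1+3\alpha/2}\le CR^{1+3\alpha/2}.$$
The base point and $R$ are arbitrary. By~\eqref{ALPHA}, $v(\cdot,t)$ is locally bounded in $C^{\sigma+\gamma}$ for some $\gamma\in(0,1-s)$. Decreasing $\gamma$ and interpolating with $|v|\le\e_1$, we may assume that this norm is small.

The right-hand side of~\eqref{GRAPH} is now bounded and continuous in $x$. We slide the paraboloids $\pm|x-x_0|^2/\e$ and let $\e\searrow0$ in~\eqref{SLIDE}. This shows that $v$ is Lipschitz in time and that~\eqref{GRAPH} holds for almost every $t$.\smallskip

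\emph{Step 3: higher regularity.} Let $\mathcal M(\psi):=W(\nabla\psi)\mathcal N(\psi)$. We have $|\delta_y^2\psi|\le C\|\psi\|_{C^{\sigma+\gamma}}|y|^{\sigma+\gamma}$ and
$$|\delta^2_y\psi(x)-\delta_y^2\psi(\widetilde x)|\le C\|\psi\|_{C^{\sigma+\gamma}}|y|^{s+\gamma}\min\{|y|,|x-\widetilde x|\}.$$
Since $\Gamma$ is smooth, \eqref{NN} shows that $\mathcal M:C^{\sigma+\gamma}\to C^\gamma$ is smooth. Its derivatives are bounded on bounded sets, uniformly as the support of $\zeta$ shrinks. Hence $D\mathcal M(v)-\mathcal L_0$ is the sum of an operator $C^{\sigma+\gamma}\to C^\gamma$ of small norm and an operator bounded on $C^\gamma$.

If $\eta$ is a cut-off function, the commutator $[D\mathcal M(v),\eta]w$ equals $w\,D\mathcal M(v)\eta$ plus an integral of $(\eta(x)-\eta(x-y))(w(x)-w(x-y))|y|^{-n-s}$ against a coefficient bounded in $C^\gamma$. It is therefore bounded from $C^{s+\gamma}$ to $C^\gamma$.

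Suppose now that $v$ is locally bounded in $L^\infty_tC_x^{j+\sigma+\gamma}$, and let $w$ be a difference quotient of a derivative of order $j$ of $v$. Then $w$ is locally bounded in $L^\infty_tC_x^{s+\gamma}$, uniformly in the increment. Differentiating~\eqref{GRAPH},
$$\partial_tw+D\mathcal M(v)w=\xi\cdot\nabla w+g,$$
with $\xi$ and $g$ locally bounded in $L^\infty_tC^\gamma_x$. For $j=0$, the operator $D\mathcal M(v)$ is replaced by its average along the segment between $v$ and its translation.

We multiply by a cut-off function $\eta(x,t)$ and use the Schauder estimate for the fractional heat equation~\cite{MP}, namely
$$\|\eta w\|_{L^\infty_tC_x^{\sigma+\gamma}}\le C\|(\partial_t+\mathcal L_0)(\eta w)\|_{L^\infty_tC_x^\gamma}.$$
The operator of small norm is absorbed in the left-hand side, and so is the first order term, by interpolation. This bounds $\eta w$ independently of the increment, and so $v$ gains one derivative. The support of $\zeta$ can be taken as small as we wish at each step, so the induction gives bounds of all orders on a fixed cylinder. The Lipschitz bounds in time follow from~\eqref{GRAPH}. This completes the proof of Proposition~\ref{FLAT}.\qed

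\end{appendix}

\end{document}
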